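\documentclass[11pt, twoside, reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

\title[Inviscid limit with large shocks]{The inviscid limit of the compressible Navier--Stokes equations with shocks of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

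\begin{document}

\begin{abstract}
We prove that solutions of the one-dimensional isentropic Navier--Stokes equations, with adiabatic exponent $1<\gamma<3$, converge as the viscosity vanishes to any given piecewise Lipschitz solution of the Euler equations with Lax shocks and no vacuum. The shocks may have arbitrary strength and may interact, and no stability condition is imposed on the viscous profiles. In particular the inviscid limit holds for Riemann problems of any amplitude. The proof goes through a uniqueness theorem for unbounded finite entropy solutions. It rests on a finite propagation estimate and on a half-space Liouville-type theorem that allows vacuum.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we study the limit $\varepsilon\to0$ for the isentropic Navier--Stokes system
\begin{equation}\label{eq:NS}
\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_t(\rho u)+\partial_x(\rho u^2+p)=\varepsilon\,\partial_{xx}u .
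\end{equation}
Here $p=\theta^2\rho^\gamma/\gamma$, $\theta=(\gamma-1)/2$ and $1<\gamma<3$. For $\varepsilon=0$ this is the Euler system.

It is a classical expectation that \eqref{eq:NS} selects the solution of the Euler system whose shocks are compressive. For weak shocks this goes back to Hoff and Liu \cite{HL89}, and to Goodman and Xin \cite{GX92} for artificial viscosity. Large perturbations of a weak shock were treated in \cite{KV21}, and solutions of small total variation in \cite{CKV24, MV26}. For strong shocks, the results we know start from data adapted to the viscous profile and rely on its stability. Stability is either assumed in spectral form \cite{Rou03, GMWZ06} or proved for small perturbations \cite{HH20}. To our knowledge, convergence was not known even for a general Riemann problem of large amplitude.

For large data, Chen and Perepelitsa \cite{CP10} proved that a subsequence converges to a weak solution of the Euler system. This limit is not known to be bounded, it may contain vacuum, and its entropy productions are only known to be signed measures. A sign for the energy alone does not rule out convex integration \cite{Kru26, CI26}. The relative entropy method for shocks \cite{DiP79, LV11, Kru20, CKV22} needs bounded solutions with traces. Talamini \cite{Tal26} recently obtained traces for genuinely nonlinear $2\times2$ systems, extending the scalar theorem of \cite{Vas01}. His result allows signed entropy production, and he names the limits of \cite{CP10} as a motivation. It requires, however, a compact strictly hyperbolic range. Its traces are also weaker than those needed in \cite{CKV22} to construct the shift of a shock.

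We identify the limit by an argument that uses neither a shift nor viscous profiles. We first show that ahead of each shock the limit coincides \emph{exactly} with the smooth flow, up to a free front. This front can be supersonic only where entropy is produced on it. A Liouville-type theorem then shows that such a front is a true shock, with the full Hugoniot dissipation. This dissipation pays for the relative energy that crosses the front.

\subsection{General setting}
A state is a pair $U=(\rho,u)$ with $\rho\ge0$, and all states with $\rho=0$ are identified with the vacuum. We set
$$
h=\rho^\theta,\qquad z=u-h,\qquad w=u+h,\qquad v=1/\rho,\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)}>0,
$$
so that $\rho=h^{2\lambda+1}$. Following \cite{LPT94}, the weak entropy pairs are
$$
\eta_g=\int g(\xi)\chi[\xi]\dif\xi,\qquad q_g=\int g(\xi)\psi[\xi]\dif\xi,
$$
$$
\chi[\xi](U)=c_\lambda\big(h^2-(\xi-u)^2\big)_+^\lambda,\qquad \psi[\xi](U)=\big(\theta\xi+(1-\theta)u\big)\chi[\xi](U),
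$$
where $c_\lambda$ is such that $\eta_1=\rho$. The weights $g=1,\xi,\xi^2/2$ give the mass, the momentum and the energy $E$.

For $V=(\bar\rho,\bar u)$ with $\bar\rho>0$, the relative energy and its flux are
\begin{equation}\label{eq:rel}
\begin{gathered}
\eta(U|V)=E-\bar u\rho u+\tfrac12(\bar u^2-\theta\bar h^2)\rho+\bar p=\rho\,\eta_L(U|V),\\
\eta_L(U|V)=\tfrac12(u-\bar u)^2+\int_v^{\bar v}(p(v')-\bar p)\dif v',\qquad q(U;V)=u\,\eta(U|V)+(p-\bar p)(u-\bar u).
\end{gathered}
\end{equation}
The mass potential $M$ of a solution satisfies $M_x=\rho$ and $M_t=-\rho u$. In the Lagrangian variable $y=M(t,x)$ the Euler system reads $v_t=u_y$, $u_t+p_y=0$, with sound speed $c=\theta\rho h$.

\begin{defi}[Piecewise Lipschitz solution]\label{def:PL}
Let $\bar U$ be a weak solution of the Euler system on $[0,T)\times\R$, continuous in time with values in $\mathbf L^1_\loc$. Assume that it takes values in a compact subset of $\{\rho>0\}$, and that it is constant on $\{x\le -L\}$ and on $\{x\ge L\}$ for some $L$. We call $\bar U$ \emph{piecewise Lipschitz} if every point $(t_0,x_0)$ has a neighborhood in $\{t\ge t_0\}$ with the following structure, in Lagrangian variables such that $y=0$ at that point. For $t>t_0$ the solution is continuous across $y=0$, and on the side $y\le0$ one of the following holds:
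\begin{enumerate}
\item[(a)] $\bar U$ is locally Lipschitz away from $(t_0,0)$, and $\partial_t\bar v$ is bounded from below;
\item[(b)] $\bar U$ is Lipschitz on each side of a $C^1$ curve $y=\bar\ell(t)$ with $\bar\ell(t_0)=0$, which is a Lax $1$-shock of strength bounded away from zero.
\end{enumerate}
The symmetric alternative, with $2$-shocks, holds on the side $y\ge0$.
\end{defi}

Case (a) allows centered rarefaction waves. The definition covers every Riemann solution without vacuum. It also covers the classical piecewise smooth solutions \cite{LY85}, including interactions whose outgoing shocks have nonzero strength. Our main result is the following.

\begin{thm}\label{thm:main}
Let $1<\gamma<3$, and let $\bar U$ be a piecewise Lipschitz solution with initial datum $U_0$. Let $U^\varepsilon$ be the smooth solutions of \eqref{eq:NS} with smooth data such that $\inf\rho_0^\varepsilon>0$ and
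\begin{equation}\label{eq:data}
\int\eta(U_0^\varepsilon|U_0)\dif x\to0,\qquad \sup_\varepsilon\int\Big(\rho^\varepsilon_0|u_0^\varepsilon-u_0|+\varepsilon^2\frac{|\partial_x\rho_0^\varepsilon|^2}{(\rho_0^\varepsilon)^3}\Big)\dif x<\infty .
\end{equation}
Then $(\rho^\varepsilon,\rho^\varepsilon u^\varepsilon)\to(\bar\rho,\bar\rho\bar u)$ in $\mathbf L^1_\loc([0,T)\times\R)$ as $\varepsilon\to0$.
\end{thm}

The solutions $U^\varepsilon$ exist globally by \cite{Hof98}. Scaling gives the large time behavior for fixed viscosity, with no smallness of the waves or of the perturbation.

\begin{coro}\label{coro:large}
Let $U_\pm$ be two states whose Riemann solution $\bar U$ has no vacuum. Let $U$ solve \eqref{eq:NS} with $\varepsilon=1$. Assume that its datum is smooth, has density bounded below, and differs by an element of $H^2\cap\mathbf L^1$ from a smooth function equal to $U_\pm$ near $\pm\infty$. Then the density and momentum of $U(st,sx)$ converge in $\mathbf L^1_\loc$ to those of $\bar U$ as $s\to\infty$.
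\end{coro}

Theorem \ref{thm:main} follows from a uniqueness result in a class that contains all inviscid limits.

\begin{defi}\label{def:fes}
A function $U$ on $(0,T)\times\R$ is a \emph{dissipative finite entropy solution} with datum $U_0$ if the following hold.
\begin{enumerate}
\item[(i)] The function $t\mapsto\int\eta(U(t)|U_0)\dif x$ is bounded and tends to $0$ as $t\to0$, and $\rho(|u|^3+h^3)\in\mathbf L^1_\loc([0,T)\times\R)$.
\item[(ii)] There is a finite signed measure $m$ on $(0,T)\times\R\times\R$ such that
\begin{equation}\label{eq:kin}
\partial_t\eta_g(U)+\partial_xq_g(U)=\int_\xi g''(\xi)\dif m\qquad\forall\,g\in C_c^2(\R).
\end{equation}
\item[(iii)] The energy production $\mu:=\int_\xi\dif m$ is nonpositive.
\end{enumerate}
\end{defi}
Here and below, limits and suprema in time disregard a null set.

\begin{thm}\label{thm:uniq}
Let $1<\gamma<3$. A piecewise Lipschitz solution is the only dissipative finite entropy solution with its initial datum.
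\end{thm}

\begin{remark}
The proof gives no rate of convergence. It does not cover the instant at which a shock forms out of a smooth flow, nor reference solutions with vacuum. The solutions $U$ in Theorem \ref{thm:uniq}, on the other hand, may be unbounded and contain vacuum.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prel} collects preliminaries. In Section \ref{sec:int} we prove an interaction estimate and deduce chain rules for unbounded solutions. In Section \ref{sec:fronts} we construct the fronts. Section \ref{sec:liou} contains the Liouville-type theorem and the resulting description of the entropy production on a curve. Theorem \ref{thm:uniq} is proved in Section \ref{sec:uniq}. Theorem \ref{thm:main} and Corollary \ref{coro:large} are proved in Section \ref{sec:NS}.

\section{Preliminaries and entropies of gas dynamics}\label{sec:prel}
We write $\mc E=1+\rho(u^2+h^2)$ and $\mc C=\rho(|u|^3+h^3)$. For $V$ in a compact subset of $\{\rho>0\}$, the function $\eta(U|V)$ is comparable to $|U-V|^2$ near $V$, and to $\mc E$ outside a neighborhood of $V$.

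On the support of $\chi$ we have $|u|\le|\xi|+h$, and $\chi\le c_\lambda h^{2\lambda}$. Hence $|\eta_g|+|q_g|\le C_g\rho$ if $g$ has compact support. If $g''$ is bounded, then $|\eta_g|\le C\mc E$ and $|q_g|\le C(\mc E+\mc C)$. We will also use the identity
\begin{equation}\label{eq:det}
\eta_fq_g-\eta_gq_f=\frac\theta2\iint\big(f(\xi)g(\xi')-f(\xi')g(\xi)\big)(\xi'-\xi)\,\chi[\xi]\chi[\xi']\dif\xi\dif\xi' .
\end{equation}

Fix a smooth even cutoff $\zeta$, nonincreasing in $|\xi|$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $g_R=g\,\zeta(\cdot/R)$. If $g''$ is bounded, then $g_R''\to g''$ boundedly as $R\to\infty$. Therefore \eqref{eq:kin} extends to such $g$, and the productions of $g_R$ converge to that of $g$ in total variation. In particular mass and momentum are conserved.

We decompose $m=m_t\dif t+m^s$, where the time marginal of $|m^s|$ is singular. We use the notation $|m|$, $|m_t|$, $|m^s|$ also for the marginals in $(t,x)$ or in $x$.

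\begin{lemma}\label{lemma:serre}
If mass and momentum are conserved in a square $Q_{2r}$, then
$$\iint_{Q_r}\rho p\le Cr^{-2}\Big(\iint_{Q_{2r}}\mc E\Big)^2 .$$
\end{lemma}
\begin{proof}
This is the planar case of \cite{Ser18}. There is a convex function $\Theta$ with $\Theta_{xx}=\rho$, $\Theta_{tx}=-\rho u$ and $\Theta_{tt}=\rho u^2+p$. The integral of $\rho p=\det D^2\Theta$ over $Q_r$ is at most the area of $\partial\Theta(Q_r)$. This set has diameter at most $Cr^{-1}\iint_{Q_{2r}}|D^2\Theta|$.
\end{proof}

Thus $\rho\in\mathbf L^{\gamma+1}_\loc\subset\mathbf L^2_\loc$. We need the following compactness theorem. By Murat's lemma, its hypotheses make the productions precompact in $H^{-1}_\loc$.

\begin{thm}[\cite{LPS96, LW07, CP10}]\label{thm:cc}
Let $U^n$ be a sequence with $\rho^{\gamma+1}+\mc C$ bounded in $\mathbf L^1_\loc$. Assume that for every $g\in C^2_c$ the distributions $\partial_t\eta_g(U^n)+\partial_xq_g(U^n)$ are locally bounded measures, uniformly in $n$. Then a subsequence of $(\rho^n,\rho^nu^n)$ converges almost everywhere.
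\end{thm}

Let $(\eta,q)$ be a field on $(0,\tau)\times I$ whose divergence is a measure $\nu$. Fix a probability density $\omega_0\in C_c^\infty(I)$. The \emph{potential} of the field is
$$
P(t,x)=\int\omega_0(x')\Big(\int_{x'}^x\eta(t,x'')\dif x''-\int_0^tq(s,x')\dif s\Big)\dif x' .
$$
It satisfies
\begin{equation}\label{eq:pot}
\partial_xP=\eta,\qquad \partial_tP+q=\int\omega_0(x')\,\nu\big(\mathrm dt\times(x',x]\big)\dif x' ,
\end{equation}
with the usual change of sign for $x<x'$. The last expression is bounded by the time marginal of $|\nu|$. If $\nu\le0$, it is nonpositive to the right of $\supp\omega_0$.

Finally, let $V(t,x)$ be a Lipschitz solution away from vacuum. The classical relative entropy identity gives $\partial_t\eta(U|V)+\partial_xq(U;V)\le\mu+\Gamma\eta(U|V)$ for some constant $\Gamma$. So the field
\begin{equation}\label{eq:field}
(\eta,q):=e^{-\Gamma t}\big(\eta(U|V),q(U;V)\big)
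\end{equation}
has nonpositive divergence. We denote its potential by $A$.

\section{Interaction estimates}\label{sec:int}
From now on $U$ is a dissipative finite entropy solution. The next lemma is a form of Varadhan's interaction identity, as used in \cite{GP13}.

\begin{lemma}\label{lemma:int}
Let $b\ge0$ be smooth, even, and constant for large $|\xi|$. Set $f=(1+\xi^2)b$, $g=f\arctan\xi$ and $\mc D_b=\eta_fq_g-\eta_gq_f\ge0$. Let $J$ be a time interval, let $\omega\in C^1_c(\R;[0,1])$, and put $e=\sup_J\int\omega\eta_f\dif x$. Then
$$
\int_J\int\omega^2\mc D_b\le C_b\,e\Big(e+|m|(J\times\supp\omega)+\int_J\int|\omega'|\big(|q_f|+|q_g|\big)\Big).
$$
\end{lemma}
\begin{proof}
Replace $f,g$ by $f_R,g_R$, so that all fields are in $\mathbf L^2_\loc$. The function $N=\int_{-\infty}^x\omega\eta_{f_R}$ lies in $[0,e]$. The measure $\partial_tN+\omega q_{f_R}$ is bounded by the time marginal of $|\omega'||q_{f_R}|+C\omega|m|$.

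Test the equation for $g_R$ with $\vartheta(t)\omega(x)$ times a mollification of $N$, where $\vartheta$ is a cutoff in $J$ with $\int|\vartheta'|\le2$. Since $|\eta_{g_R}|\le2\eta_f$, removing the mollification gives the estimate for $f_R,g_R$. By \eqref{eq:det} the truncated determinant increases to $\mc D_b$ as $R\to\infty$.
\end{proof}

We call $g\in C^2$ \emph{admissible} if $g''$ is bounded and $g/(1+\xi^2)$ is a Lipschitz function of $\arctan\xi$. The weights $1,\xi,\xi^2$ are admissible. By \eqref{eq:det}, for admissible $f,g$ we have
\begin{equation}\label{eq:dom}
|\eta_{f_R}q_{g_R}-\eta_{g_R}q_{f_R}|\le C\mc D_1\in\mathbf L^1_\loc,
\end{equation}
uniformly in $R$.

\begin{prop}[Chain rules]\label{prop:chain}
\textup{(1)} For $\phi\in C^1(\R^2)$,
$$
\partial_t\big(\phi(t,M)\rho u\big)+\partial_x\big(\phi(t,M)(\rho u^2+p)\big)=\rho u\,\phi_t+\rho p\,\phi_y .
$$
\textup{(2)} Let $g\ge0$ be admissible, and let $\varphi\in C^1(\R;[0,1])$ be nonincreasing with bounded derivative. With the notation \eqref{eq:field}, to the right of $\supp\omega_0$ we have
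$$
\dive\big(\varphi(A)(\eta_g,q_g)\big)\ge|\varphi'(A)|\,(q\eta_g-\eta q_g)-\|g''\|_\infty\big(\varphi(A)|m_t|\dif t+|m^s|\big).
$$
\end{prop}
\begin{proof}
We begin with (2). By \eqref{eq:rel}, the field $(\eta,q)$ is a combination with Lipschitz coefficients of the pairs generated by $1,\xi,\xi^2$ and of a constant pair. Truncate these three weights, and call the resulting field $(\eta_R,q_R)$ and its potential $A_R$. Then $A_R(t,\cdot)\to A(t,\cdot)$ uniformly for a.e.\ $t$. By \eqref{eq:pot}, $\partial_tA_R+q_R\le n_R(\mathrm dt)$ for a nonnegative measure $n_R$ whose mass tends to zero.

Let $A_R^\delta$ be a mollification of $A_R$, and let $\vartheta\ge0$ be a test function. The divergence of $\varphi(A_R^\delta)(\eta_{g_R},q_{g_R})$, tested with $\vartheta$, is at least
$$
\iint\vartheta|\varphi'(A_R^\delta)|\big(q_R^\delta\eta_{g_R}-\eta_R^\delta q_{g_R}\big)-\int\vartheta\,\varphi(A_R^\delta)|g_R''|\dif|m|-C\|n_R\|\sup_t\int\vartheta\eta_g\dif x .
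$$
Here we used $\varphi'\le0$ and $0\le\eta_{g_R}\le\eta_g$.

Let $\delta\to0$. The first term converges because the truncated fields are in $\mathbf L^2_\loc$. For the second, $A_R^\delta(t,x)\to A_R(t,x)$ at every $x$ for a.e.\ $t$, and on $m^s$ we use $\varphi\le1$. Then let $R\to\infty$, using \eqref{eq:dom}.

The proof of (1) is the same, with $M$ in place of $A$ and $g=\xi$. Both divergences now vanish in the limit, so we get an equality. The determinant is $\eta_1q_\xi-\eta_\xi q_1=\rho p$.
\end{proof}

\section{Finite propagation and fronts}\label{sec:fronts}
On unbounded solutions the relative energy can travel at any speed. We show that every excess over the sound speed is paid for by the production of one more entropy.

\begin{lemma}\label{lemma:alg}
Let $V_0$ be a state away from vacuum and let $c_0>c(V_0)$. There are a neighborhood $\mc N$ of $V_0$ and an admissible weight $F\ge0$ with the following properties. The entropy $\eta_F$ vanishes near $\overline{\mc N}$, and for $g=1+F$,
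\begin{equation}\label{eq:alg}
q(U;V)\,\eta_g(U)-\eta(U|V)\,q_g(U)\ge-c_0\,\eta(U|V)\qquad\forall\,U,\ \forall\,V\in\mc N .
\end{equation}
For every $\epsilon>0$, the same inequality holds for $g=1+\epsilon F$ with some constant $c_\epsilon$ in place of $c_0$.
\end{lemma}
\begin{proof}
\textbf{1.} By Galilean invariance we take $V_0$ at rest, with $h=h_0$. Write $\eta=\eta(U|V)$, and for $U\ne V$ set
$$
S=-\frac{(p-\bar p)(u-\bar u)}{\eta},\qquad \xi_F=\frac{\int\xi F\chi}{\int F\chi},\qquad \Delta=\eta\,\eta_F\big(\theta(u-\xi_F)-S\big),
$$
with $\Delta=0$ if $\eta_F=0$. For $g=1+\epsilon F$ the left side of \eqref{eq:alg} equals $-\rho S\eta+\epsilon\Delta$. It vanishes at the vacuum, so we assume $\rho>0$.

The integral in \eqref{eq:rel} is at least $(p-\bar p)^2/(2\max\{c,\bar c\}^2)$, with strict inequality if $\rho\ne\bar\rho$. Hence
\begin{equation}\label{eq:S}
\rho S<\max\{c,\bar c\}.
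\end{equation}
Let $h_1>h_0$ be the value of $h$ at which $c=c_0$, and fix $-h_1<k'<k<-h_0$. Choose $\mc N$ so that $\bar c<c_0$, $\bar u-h_1<k'$ and $\bar z>k$ on $\overline{\mc N}$. By \eqref{eq:S}, the function $B:=\eta\,(\rho S-c_0)_+$ vanishes unless $h>h_1$ and $u<\bar u$. In that case $z\le k'$.

We take $F=(k-\xi)_+^2\,b(\xi)$. Here $b$ is smooth and nonincreasing, equals $1$ for $\xi\le-R_1-1$, and is positive exactly on $(-\infty,k)$. We also require $e^{N\xi}b$ to be nonincreasing on $[-R_1,k]$. The constants $R_1$ and $N$ are chosen below. We will use repeatedly that $\xi_f\le\xi_{f'}$ whenever $f/f'$ is nonincreasing. In particular $\xi_F\le u$.

If $S\le0$, then $\Delta\ge0$. If $S>0$ and $h<\bar h$, then $u>\bar u$, so $z>\bar z$ and $\eta_F=0$. It remains to study
$$\Sigma=\{h\ge\bar h,\ u\le\bar u,\ z\le k\}.$$

\step{2} Consider the states of $\Sigma$ with $z\le-R_1$. Put $Q=(\xi-\bar u)^2$ and $G=(k-\xi)_+^2$. A direct computation gives
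$$\theta(u-\xi_Q)=\frac{2p(\bar u-u)}{\eta_Q}\le \frac{Ch^2}{|z|}.$$
Moreover $\eta\ge\frac12\eta_Q-C\rho$, and $\eta_Q$ is comparable to $\rho z^2$. So for large $R_1$,
$$
S\le\theta(u-\xi_Q)+Ch^2/|z|^3 .
$$

The ratio $G/Q$ is nonincreasing and at most $1$. On $[z,z+3h/4]$ its slope is at most $-\kappa/z^2$, for some $\kappa>0$. The intervals $[z,z+h/4]$ and $[z+h/2,z+3h/4]$ each carry a fixed fraction of the measure $Q\chi\dif\xi$. Computing the covariance of $\xi$ and $G/Q$ for this measure, we get $\xi_Q-\xi_G\ge\kappa h^2/z^2$ with a smaller $\kappa$. Since $\xi_F\le\xi_G$, we can fix $R_1$, independently of $b$, so that
\begin{equation}\label{eq:large}
\theta(u-\xi_F)-S\ge\tfrac12\theta\kappa\,h^2/z^2\qquad\text{on }\Sigma\cap\{z\le-R_1\}.
\end{equation}

\step{3} The set $\Sigma\cap\{z\ge-R_1\}$ is compact and does not contain $V$. By \eqref{eq:S}, on this set $S\le\theta h-\kappa'$ for some $\kappa'>0$, uniformly in $V\in\overline{\mc N}$. There the function $e^{N\xi}F\chi/(\xi-z)^\lambda$ is nonincreasing for $\xi>z$, so $\xi_F\le z+(\lambda+1)/N$. For large $N$ we obtain $\theta(u-\xi_F)>S$.

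Thus $\Delta\ge0$ everywhere, and $\Delta>0$ on $\Sigma\cap\{z\le k'\}$. As $z\to-\infty$ in $\Sigma$, \eqref{eq:large} gives $\Delta\ge C^{-1}\rho^2h^2z^2$, while $B\le C\rho^2h^2|z|$. Hence $B\le C\Delta$ everywhere, which gives \eqref{eq:alg} after multiplying $F$ by $C$. Also $B\le\epsilon\Delta$ outside a compact set, on which $\rho S$ is bounded. This gives the last claim.
\end{proof}

Let $V$ be a Lipschitz solution with values in $\mc N$. Let $\varphi_\delta=\varphi(\cdot/\delta)$, where $\varphi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Proposition \ref{prop:chain} and Lemma \ref{lemma:alg} give, to the right of $\supp\omega_0$,
\begin{equation}\label{eq:key}
\dive\big(\varphi_\delta(A)(\rho+\eta_F,\ \rho u+q_F)\big)\ge-c_0|\varphi_\delta'(A)|A_x-\|F''\|_\infty\big(\varphi_\delta(A)|m_t|\dif t+|m^s|\big).
\end{equation}
Notice that $\int|\varphi'_\delta(A)|A_x\dif x\le1$ and $\eta_F\le C\eta$.

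In the next two propositions we assume that $\int_I\eta(U(t)|U_0)\dif x\to0$ as $t\to0$, on an interval $I$ around $0$. We let $V$ be a Lipschitz solution near $(0,0)$ in $\{t\ge0\}$, away from vacuum, and we set $V_0=V(0,0)$ and $M(0,0)=0$.

\begin{prop}\label{prop:calm}
If $U_0=V(0,\cdot)$ near $0$, then $U=V$ in a neighborhood of $(0,0)$ in $\{t>0\}$.
\end{prop}
\begin{proof}
Take $r$ small, $\supp\omega_0\subset(-r,r)$, and a nonzero $\omega\ge0$ in $C^1_c(r,2r)$. As $s\to0$ we have $A(s,\cdot)\to0$ uniformly. Testing \eqref{eq:key} with $\omega$ we get
$$
\int\omega\,\varphi_\delta(A)(\rho+\eta_F)(t,x)\dif x\ge\int\omega\rho_0\dif x-o(1)\qquad\text{as }t\to0,
$$
uniformly in $\delta$. So for small $t$, independently of $\delta$, the function $\varphi_\delta(A(t,\cdot))$ is not identically zero on $\supp\omega$. Since $A$ is nondecreasing in $x$, this gives $A(t,r)\le0$. The reflection $(x,u)\mapsto(-x,-u)$ gives $A(t,-r)\ge0$. Hence $\int_{-r}^r\eta\dif x=0$.
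\end{proof}

\begin{prop}\label{prop:front}
Assume that $U_0=V(0,\cdot)$ to the left of $0$ and that $U_0(0+)\ne V_0$. Let $c_0>c(V_0)$. Then there are $\tau,r>0$ and an absolutely continuous curve $x=X(t)$, with $X(0)=0$, such that:
\begin{enumerate}
\item $U=V$ a.e.\ on $\{0<t<\tau,\ -r<x<X(t)\}$;
\item $\ell(t)=M(t,X(t))$ is absolutely continuous, and $\sigma:=-\ell'\ge c_0$;
\item for a.e.\ $t$, either $\sigma(t)=c_0$ or $|m_t|(\{X(t)\})>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $r$ and $\tau$ small. By Proposition \ref{prop:calm} we have $U=V$ near $x=-r$ for $t<\tau$, and we place $\supp\omega_0$ there, to the left of $-r$. Then $A=\int_{-r}^x\eta$. Since $U_0(0+)\ne V_0$, the value $A(t,r)$ is bounded away from zero. Put
$$
X^0(t)=\sup\{x:A(t,x)=0\},\qquad \ell^0(t)=M(t,X^0(t)),\qquad \ell_\delta(t)=\int M\,|\varphi_\delta'(A)|A_x\dif x .
$$
As $\delta\to0$ we have $\ell_\delta\to\ell^0$ and $\varphi_\delta(A)\to\mathbf 1_{\{x\le X^0(t)\}}$.

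Test \eqref{eq:key} with a function $\omega(x)$ that rises from $0$ to $1$ in the zone near $-r$ where $U=V$. We have
$$
\int\omega\varphi_\delta(A)\rho=\ell_\delta-\int\omega'M,\qquad \int\omega\varphi_\delta(A)\eta_F\le C\delta,\qquad \int\omega'(\rho u+q_F)=-\frac{\mathrm d}{\mathrm dt}\int\omega'M .
$$
Letting $\delta\to0$ we get, for a.e.\ $s<t$,
\begin{equation}\label{eq:front}
\ell^0(s)-\ell^0(t)\le c_0(t-s)+\|F''\|_\infty\Big(\int_s^t|m_{t'}|\big((-r,X^0(t')]\big)\dif t'+|m^s|\big([s,t]\times I\big)\Big).
\end{equation}
Letting $s\to0$ before $\delta\to0$, we also get $\liminf_{t\to0}\ell^0(t)\ge0$.

So $\ell^0$ has bounded variation. Inequality \eqref{eq:front} holds as well with $(c_\epsilon,\epsilon F)$ in place of $(c_0,F)$, for every $\epsilon>0$. Hence the negative variation of $\ell^0$ is absolutely continuous.

For $x\le X^0(t)$ the function $M$ is the mass potential of $V$. Therefore $X^0$ is continuous outside a countable set. The measure $m$ vanishes in the interior of the region where $U=V$. Differentiating \eqref{eq:front} thus gives
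$$-(\ell^0)'(t)\le c_0+\|F''\|_\infty|m_t|(\{X^0(t)\})\qquad\text{for a.e. }t.$$
Finally set
$$\ell(t)=\min\Big\{0,\inf_{s\le t}\big(\ell^0(s)+c_0s\big)\Big\}-c_0t .$$
This function is absolutely continuous and $\ell\le\ell^0$. For a.e.\ $t$, either $\ell'=-c_0$, or $\ell=\ell^0$ and $\ell'=(\ell^0)'$. We let $X(t)$ be the point where the mass potential of $V$ equals $\ell(t)$, and reduce $\tau$ if needed.
\end{proof}

\section{Half space Liouville-type theorem}\label{sec:liou}
Fix a state $V$ away from vacuum and a finite measure $m_0$ on $\R$. Let $Q_r(t_0)=(t_0-r,t_0+r)\times(-r,r)$.

\begin{thm}\label{thm:liou}
Assume that there is a function $U$ on $\R^2$, equal to $V$ for $x<0$, such that
\begin{equation}\label{eq:half}
\begin{gathered}
\partial_t\eta_g(U)+\partial_xq_g(U)=\langle m_0,g''\rangle\,\delta_{x=0}\qquad\forall\,g\in C^2_c,\\
\sup_{t_0,r}\ r^{-2}\iint_{Q_r(t_0)}\mc C(U)\le C_* .
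\end{gathered}
\end{equation}
Then $\Phi:=\psi[\,\cdot\,](V)+m_0''$ equals $\psi[\,\cdot\,](U_+)$ for some state $U_+$.
\end{thm}

As in \cite{Tal26}, we compare the Hamiltonians of an entropy and of a complementary entropy with disjoint support. The complementary entropies used there are singular at the vacuum. We build a substitute out of weak entropies alone.

Let $\Lambda$ be the operator $(-\partial_\xi^2)^\lambda$ divided by $c_\lambda\Gamma(2\lambda+1)$. For $|s|<1$ and all $\lambda>0$ one has \cite{DKK17}
$$
(-\partial_s^2)^\lambda(1-s^2)_+^\lambda=\Gamma(2\lambda+1),\qquad (-\partial_s^2)^\lambda\big[s(1-s^2)_+^\lambda\big]=\Gamma(2\lambda+2)\,s .
$$
Since $\theta(2\lambda+1)=1$, it follows that
\begin{equation}\label{eq:holes}
\wt\chi:=1-\Lambda\chi=0,\qquad\wt\psi:=\xi-\Lambda\psi=0\qquad\text{for }\xi\in(z,w).
\end{equation}
Fractional derivatives of $\chi$ are central to \cite{LPS96}. The pair $(\wt\chi,\wt\psi)$ is analogous to the density of holes in generalized hydrodynamics \cite{Doy20}. In general it is only a distribution in $\xi$, and it has no sign. We will show that its normal trace $\xi-\Lambda\Phi$ vanishes on the convex hull of $\{\Phi\ne0\}$, and that this determines $\Phi$.

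\begin{proof}
\textbf{1.} \emph{Setting.} Let $\mc S$ be the set of all $U$ as in the statement, with the same $V$, $m_0$ and $C_*$. It is invariant under time translations and dilations. By Lemma \ref{lemma:serre} and Theorem \ref{thm:cc} it is compact for convergence almost everywhere, and $\rho$ is bounded in $\mathbf L^{\gamma+1}_\loc$ on $\mc S$. From now on $x\ge0$.

For $\xi$ in a compact set we have $\chi+|\psi|\le C(1+\rho)$. The Fourier transforms of $\chi$ and of $(\xi-u)\chi/h$ are bounded by $Ch^\lambda|\omega|^{-\lambda-1}$. Also $\|\chi\|_{H^\lambda}\le C(1+\rho)$, and the local $H^\lambda$ norms of $\psi$ are at most $C(1+\rho h)$.

Testing \eqref{eq:half} with a fixed function of $(t,x)$ expresses $\Phi$ as an average of $\chi$ and $\psi$. So $\Phi$ is continuous and belongs to $\mathbf L^1\cap H^\lambda_\loc$. For each $\xi$, the Hamiltonian
$$H[\xi](t,x)=\int_0^x\chi[\xi]\dif x'\qquad\text{satisfies}\qquad \partial_tH=\Phi-\psi .$$
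Since $\gamma+1>2$, Morrey's inequality shows that $H[\xi](t,x)$ is jointly continuous in $(U,\xi,t,x)$.

If $\Phi\equiv0$, we take for $U_+$ the vacuum. Otherwise let $(a,b)$ be the convex hull of the open set $\{\Phi\ne0\}$.

\step{2} \emph{A transport inequality.} Let $(\chi,\psi)$ and $(\wt\chi,\wt\psi)$ denote for the moment any two divergence free fields in $x>0$, bounded by $C(1+\rho)$. Assume that they have constant normal traces $\Phi,\wt\Phi$, and let $H,K$ be their Hamiltonians. Assume also that $\chi\ge0$ and $H\ge\kappa x$. Put
$$G=\Phi K-\wt\Phi H,\qquad J=\psi\wt\chi-\chi\wt\psi .$$
Let $\vartheta_T=\vartheta(t/T)$ for a fixed cutoff $\vartheta$. We claim that
\begin{equation}\label{eq:transport}
\iint\vartheta_T\,\mathbf 1_{\{H<1\}}\,\chi\,|G|\le\iint_{\{x<1/\kappa\}}\vartheta_T|J|+C',
\end{equation}
with $C'$ independent of $T$.

Indeed, the derivative $\chi\partial_t+\psi\partial_x$ sends $H$ to $\Phi\chi$, $K$ to $\wt\Phi\chi+J$, and $G$ to $\Phi J$. The functions $H,K,G$ vanish at $x=0$ and are bounded on $\{x\le1/\kappa\}$. If $\Phi\ne0$, test the first field with $\vartheta_T(1-H)_+|G|$ and divide by $|\Phi|$. If $\Phi=0$, test it with $\vartheta_T(1-H)_+K$ and use
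$$\int(1-H)_+\chi\dif x=\frac12=\int\mathbf 1_{\{H<1\}}H\chi\dif x .$$
This proves \eqref{eq:transport}. We also note that $\int\mathbf 1_{\{H<1\}}\chi\dif x=1$.

\step{3} \emph{Nondegeneracy.} We claim that $H[\xi](0,1)>0$ for all $U\in\mc S$ and $\xi\in(a,b)$. By compactness and invariance it then follows that
\begin{equation}\label{eq:nondeg}
H[\xi](t,x)\ge\kappa x\qquad\text{on $\mc S$, locally uniformly in }\xi\in(a,b).
\end{equation}

Suppose that $H[\xi](0,1)=0$. Blowing up at the origin we find $U\in\mc S$ with $H[\xi](0,\cdot)\equiv0$. Let $\bar H=H[\xi]-\Phi(\xi)t$ and $\beta=\arctan$. We have
$$|\partial_t\bar H|\le C\chi(1+h),\qquad \int\beta'(\bar H)\chi\dif x\le\pi,\qquad \chi(1+h)^4\le C(1+\mc C).$$
So H\"older's inequality gives, for $R\ge|t|$,
$$
\frac1R\Big|\int_R^{2R}\beta(\bar H(t,x))\dif x\Big|\le\frac CR\,|t|^{3/4}(R^2)^{1/4}\longrightarrow0\qquad\text{as }R\to\infty .
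$$
Thus $\lim_{x\to\infty}H[\xi](t,x)=\Phi(\xi)t$ for all $t\in\R$. Since $H\ge0$, we conclude that $\Phi(\xi)=0$ and $\chi[\xi](U)\equiv0$. In particular the claim holds wherever $\Phi\ne0$.

Choose now $\xi_1<\xi<\xi_2$ with $\Phi(\xi_1)\Phi(\xi_2)\ne0$. As $\chi[\xi]\equiv0$, we have $\chi[\xi_1]\chi[\xi_2]\equiv0$. So Step 2 applies to the fields at $\xi_1$ and $\xi_2$, with $J=0$. By \eqref{eq:transport}, a limit of time translates of $U$ satisfies $G=0$ a.e.\ on the set
$$\{0<t<1,\ H[\xi_1]<1,\ \chi[\xi_1]>0\},$$
which has positive measure. Hence $\partial_xG=0$ a.e.\ on this set. But there $\partial_xG=-\Phi(\xi_2)\chi[\xi_1]\ne0$. This contradiction proves the claim.

\step{4} \emph{The complementary trace vanishes.} Let $\wt\chi,\wt\psi$ be as in \eqref{eq:holes}, and set $\wt\Phi=\xi-\Lambda\Phi\in H^{-\lambda}_\loc$ and $K=x-\Lambda H$. We show that $\wt\Phi=0$ near any $\xi_0\in(a,b)$.

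Fix a compact interval $I\subset(a,b)$ around $\xi_0$. Denote by a superscript $\delta$ the convolution in $\xi$ with an even mollifier supported in $[-\delta,\delta]$. Up to a constant pair, $(\wt\chi^\delta,\wt\psi^\delta)[\xi]$ is a weak entropy pair whose weight is smooth and decays like $|\xi'|^{-1-2\lambda}$. So Step 2 applies to $(\chi^\delta,\psi^\delta)$ and $(\wt\chi^\delta,\wt\psi^\delta)$ for each $\xi\in I$. We call $G_\delta,J_\delta$ the corresponding quantities.

By \eqref{eq:holes}, $J_\delta$ vanishes unless $\xi$ is within distance $\delta$ of $z$ or $w$. In that case the Fourier bounds give
$$
\chi^\delta+\frac{|\psi^\delta|}{1+h}\le C(h\delta)^\lambda,\qquad |\wt\chi^\delta|+\frac{|\wt\psi^\delta|}{1+h}\le C\big(1+(h/\delta)^\lambda\big).
$$
Hence $|J_\delta|\le C(1+\rho)$ and $\int_I|J_\delta|\dif\xi\le C\delta(1+\rho)$.

Divide \eqref{eq:transport} by $T$, integrate over $I$, and let $T\to\infty$ using Fatou's lemma. We find a time translate $U_\delta\in\mc S$ of $U$ for which
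$$
\int_I\int_0^1\int\mathbf 1_{\{H^\delta<1\}}\,\chi^\delta\,|G_\delta|\dif x\dif t\dif\xi\le C\delta .
$$
Along a subsequence, $U_\delta$ converges to an element of $\mc S$, to which $\chi,H,K$ now refer. For a.e.\ $t$ and all $x$, the mollified Hamiltonians of $U_\delta$ converge in $H^\lambda$ and in $H^{-\lambda}_\loc$ respectively.

By Step 2 and \eqref{eq:nondeg}, the set $\{0<t<1,\ H[\xi_0]<1,\ \chi[\xi_0]>0\}$ has positive measure. So there are an open interval $I'\ni\xi_0$ and a set $Z$ of positive measure such that, at the points of $Z$, we have $\overline{I'}\subset(z,w)$ and $G_\delta\to0$ in $\mathbf L^1(I')$ along a further subsequence. Therefore
$$
\langle K,g\Phi\rangle-\langle\wt\Phi,gH\rangle=0\qquad\text{on }Z,\quad\forall\,g\in C_c^\infty(I').
$$
The left side is absolutely continuous in $x$, so its derivative vanishes a.e.\ on $Z$. By \eqref{eq:holes} this derivative is $-\langle\wt\Phi,g\chi\rangle$. We let $g$ range over a countable dense set and fix a suitable point of $Z$. At that point $\chi$ is smooth and positive on $I'$, so $\wt\Phi=0$ on $I'$.

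\step{5} \emph{Conclusion.} We have shown that $\Lambda\Phi=\xi$ on $(a,b)$. Since $\Phi\in\mathbf L^1$, the pairing of $\Lambda\Phi$ with translates of a test function is bounded. Hence $(a,b)$ is bounded.

Let $U_+$ be the state with $z=a$ and $w=b$. The difference $d=\Phi-\psi[\,\cdot\,](U_+)$ belongs to $H^\lambda$ and is supported in $[a,b]$. By \eqref{eq:holes}, $\Lambda d=0$ in $(a,b)$. Approximating $d$ in $H^\lambda$ by elements of $C_c^\infty(a,b)$, we get $\langle\Lambda d,d\rangle=0$. Thus $d=0$.
\end{proof}

We now apply the theorem to a front. For $\sigma\ge c(V)$, let $\mathsf H(\sigma,V)$ be the right state of the $1$-shock with left state $V$ and Lagrangian speed $-\sigma$. Let $D(\sigma,V)\ge0$ be the energy that this shock dissipates per unit time. For $\sigma=c(V)$ we have $\mathsf H=V$ and $D=0$.

\begin{prop}\label{prop:trace}
In the setting of Proposition \ref{prop:front}, for a.e.\ $t$ with $\sigma(t)>c_0$ we have
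$$m_t(\{X(t)\}\times\R)=-D\big(\sigma(t),V(t,X(t))\big).$$
\end{prop}
\begin{proof}
\textbf{1.} For a.e.\ $t_0$ the following hold.
\begin{itemize}
\item The curve $X$ is differentiable at $t_0$.
\item The measure $|m|$ has finite upper $1$-density at $(t_0,X(t_0))$.
\item The blow-ups of $m$ at this point converge to $m_0\otimes\mathrm dt$ on the tangent line, where $m_0=m_{t_0}(\{X(t_0)\}\times\cdot\,)$.
\end{itemize}
This follows from the Lebesgue differentiation theorem, together with the fact that the part of $|m|$ off the curve has zero density at $\mc H^1$-a.e.\ point of the curve \cite[Theorem 2.56]{AFP00}. After a translation and a Galilean transformation, the point is the origin and the tangent line is $x=0$.

\step{2} Let $g\in C^2$ be equal to $\xi|\xi|$ for $|\xi|\ge1$. The flux of the weight $\xi|\xi|$ is $u\eta_{\xi|\xi|}+\theta\int(\xi-u)\xi|\xi|\chi$. Both terms are nonnegative, and by homogeneity their sum is comparable to $\mc C$. So $q_g\ge C^{-1}\mc C-C\mc E$.

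Test the equation for $g$ with $\vartheta(t/r)\omega(x)$, where $\omega$ is supported in $[-2r,2r]$, $\omega'=3$ on $(-2r,-r)$ and $\omega'=-1$ on $(-r,2r)$. For small $r$ we have $U=V$ on $Q_{2r}\cap\{x<-r\}$. Since $\mc E\le\epsilon\,\mc C+C_\epsilon$, the quantity $\alpha(r)=r^{-2}\iint_{Q_r}\mc C$ satisfies
\begin{equation}\label{eq:iter}
\alpha(r)\le\tfrac12\alpha(2r)+C+Cr^{-1}|m|(Q_{2r}).
\end{equation}
Hence $\alpha$ is bounded as $r\to0$.

By Lemma \ref{lemma:serre} and Theorem \ref{thm:cc}, a sequence of blow-ups converges to a solution of the equation in \eqref{eq:half}, for which $\alpha$ is bounded on $(0,\infty)$. This limit satisfies \eqref{eq:iter} around every point of the line $x=0$. Iterating from large scales gives the bound in \eqref{eq:half}.

\step{3} By Theorem \ref{thm:liou}, $m_0''=\psi[\,\cdot\,](U_+)-\psi[\,\cdot\,](V)$. The right side has compact support and $m_0$ is finite, so $m_0$ has compact support. Testing with $1$ and $\xi$ gives the Rankine--Hugoniot conditions, with mass flux $\sigma>0$. In particular $U_+$ is not the vacuum.

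By Proposition \ref{prop:front}, $m_0\ne0$, so $U_+\ne V$. Since $\sigma>c(V)$, it follows that $U_+=\mathsf H(\sigma,V)$. Testing with $\xi^2/2$ concludes the proof.
\end{proof}

\section{From traces to uniqueness}\label{sec:uniq}
For two states $V,W$ away from vacuum, set
$$
f(\sigma;V,W)=(p_V-p_W)(u_V-u_W)+\sigma\,\eta_L(V|W)-D(\sigma,V).
$$
This is the flux of $\eta(\,\cdot\,|W)$ that leaves a shock of speed $-\sigma$. The computation in the next lemma is that of \cite{DiP79, LV11}.

\begin{lemma}\label{lemma:shock}
Let $W=\mathsf H(\bar\sigma,\bar V)$ with $\bar\sigma>c(\bar V)$. There are $\kappa,C>0$, locally uniform in $(\bar\sigma,\bar V)$, such that for all $V$ near $\bar V$ and all $\sigma\ge c(V)$,
$$f(\sigma;V,W)\le-\kappa(\sigma-\bar\sigma)^2+C|V-\bar V|^2 .$$
\end{lemma}
\begin{proof}
Write $\mathsf H=\mathsf H(\sigma,V)$. The Rankine--Hugoniot conditions give
$$
D=\sigma\max_{v\le v_V}\Big\{\tfrac12\sigma^2(v_V-v)^2-\int_v^{v_V}(p-p_V)\Big\},
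$$
and the maximum is attained at $v_{\mathsf H}$. Hence $\partial_\sigma D=\eta_L(V|\mathsf H)$. This quantity has positive derivative for $\sigma>c(V)$ and grows at least quadratically. So $f$ is strictly concave in $\sigma$, and $f\le-\kappa\sigma^2$ for large $\sigma$.

The same conditions give $f=(p_{\mathsf H}-p_W)(u_{\mathsf H}-u_W)+\sigma\eta_L(\mathsf H|W)$. Thus $f$ vanishes together with its gradient in $(\sigma,V)$ at $(\bar\sigma,\bar V)$, where $\partial_\sigma^2f<0$. Taylor's formula gives the estimate for $\sigma$ near $\bar\sigma$. Concavity and continuity give it in the remaining range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
\textbf{1.} \emph{Reduction to a local statement.} Let $t_0$ be the largest time such that $U=\bar U$ on $(0,t_0)\times\R$, and suppose $t_0<T$. Then
$$\int_I\eta(U(t)|\bar U(t_0))\dif x\to0\qquad\text{as }t\downarrow t_0$$
on every bounded interval $I$. For $t_0=0$ this is assumed. For $t_0>0$ it follows from $\mu\le0$, from the weak continuity of $(\rho,\rho u)$ in $\mathbf L^1_\loc$, and from \eqref{eq:rel}.

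We show below that $U=\bar U$ in a forward neighborhood of each point $(t_0,x_0)$. By compactness, $U=\bar U$ on $(0,t_0+\tau)\times[-L-2,L+2]$ for some $\tau>0$.

Let $U_-$ be the left constant state, and truncate the weights in $\eta(U|U_-)$ and $q(U;U_-)$ as in Section \ref{sec:int}. For large $R$ the truncated pair is bounded by $C_R\,\eta(U|U_-)$, so it has no flux at $-\infty$. Integrate its balance over $(0,t)\times(-\infty,-L-1)$ and let $R\to\infty$. Since $\mu\le0$, we get $U=U_-$ there for $t<t_0+\tau$. The same holds on the right, which contradicts the definition of $t_0$.

\step{2} \emph{The comparison function.} Move $(t_0,x_0)$ to the origin. By Proposition \ref{prop:calm}, for small times $U=\bar U$ near $x=\pm r$, where $r$ is small.

If case (a) of Definition \ref{def:PL} holds on the side $y\le0$, we put $W=\bar U$ there and $X_-=-r$.

If case (b) holds, let $V$ be the local Lipschitz solution whose datum is $\bar U(0,\cdot)$ for $x<0$, extended by a constant. The shock is supersonic with respect to its left state, so $V=\bar U$ to its left. Put $\bar\sigma=-\bar\ell'$. Fix $c_0\in(c(V_0),\bar\sigma(0))$ close to $c(V_0)$. Let $X_-=X$, $\ell$ and $\sigma$ be given by Proposition \ref{prop:front}. In Lagrangian variables we define
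$$
W(t,y)=\bar U\big(t,\,y\,\bar\ell(t)/\ell(t)\big)\qquad\text{for }\ell(t)<y\le0,
$$
and we extend $W$ for $y\le\ell(t)$ by the state $\bar U(t,\bar\ell(t)+)$ behind the shock.

We proceed symmetrically on the side $y\ge0$, obtaining $X_+$. Let $R(t)$ be the sum of $|\sigma-\bar\sigma|+|\ell-\bar\ell|/t$ over the shocks, of which there are at most two. By Proposition \ref{prop:trace} we have $\sigma\in\mathbf L^2$, because $m$ is finite and $D$ grows faster than $\sigma^2$. Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\int_0^tR^2\le C\sum\int_0^t(\sigma-\bar\sigma)^2 .
\end{equation}
Write $W=(\bar v,\bar u)$ and $j=\bar\ell/\ell$. Since $|\ell|\ge c_0t$, we have $j\le C$ and $|1-j|+|\ell j'|\le CR$. Hence, between the fronts,
\begin{equation}\label{eq:res}
|\bar u_t+\bar p_y|+|\bar v_t-\bar u_y|\le CR,\qquad\bar u_y\ge-C .
\end{equation}

\step{3} \emph{The relative energy in the bulk.} We evaluate $W$ at $(t,M(t,x))$. For smooth $W$, formula \eqref{eq:rel} and Proposition \ref{prop:chain}(1) give
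$$
\partial_t\eta(U|W)+\partial_xq(U;W)=\mu-\rho(u-\bar u)(\bar u_t+\bar p_y)+p'(\bar v)(1-\rho\bar v)(\bar v_t-\bar u_y)-\bar u_y\,\Pi,
$$
where
$$\Pi=\rho(p-\bar p)-p'(\bar v)(1-\rho\bar v)\ge0 .$$
For our $W$ we mollify and pass to the limit. On $\{\rho>0\}$ the derivatives converge a.e. On $\{\rho=0\}$ the terms after $\mu$ reduce to $p'(\bar v)\bar v_t\le C(1+R)\eta(U|W)$.

Let $\mc H(t)=\int_{X_-}^{X_+}\eta(U|W)\dif x$ and $\mc H^*(t)=\sup_{s\le t}\mc H(s)$. By Step 1, $\mc H^*(t)\to0$ as $t\to0$, so we may assume $\mc H^*\le1$. We have
$$\rho|u-\bar u|+|1-\rho\bar v|\le C\big((1+\sqrt\rho)\sqrt\eta+\eta\big).$$
By \eqref{eq:res}, the residual terms therefore contribute at most $CR\sqrt{\mc H}$.

It remains to control $\Pi$. Take $k$ larger than $|z|+|w|+1$ on the ranges of $W$, of $\bar U$ and of the solutions $V$. Then $\Pi\le C\eta(U|W)+\rho p\,\mathbf 1_{\{h\ge4k+4\}}$.

We apply Lemma \ref{lemma:int} with $b=0$ on $[-k,k]$ and $b=1$ for $|\xi|\ge k+1$. We choose $\omega$ with $\omega'$ supported near $\pm r$, where $U=\bar U$. Then the flux term vanishes and $e\le C\mc H^*(t)$. By \eqref{eq:det}, $\mc D_b\ge C^{-1}\rho p$ when $h\ge4k+4$. Hence
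$$
\int_0^t\int_{X_-}^{X_+}\Pi\le C\mc H^*(t)\Big(t+\mc H^*(t)+|m|\big((0,t)\times[-2r,2r]\big)\Big)=o(1)\,\mc H^*(t).
$$

\step{4} \emph{The fronts.} In case (a) there is no flux at $X_-$. In case (b) we have $U=V$ to the left of $X_-$. Testing with cutoffs that rise just to the left of the front, we see that it contributes
$$
f(\sigma;V,W)+D(\sigma,V)+m_t(\{X_-(t)\}\times\R),
$$
where $V$ and $W$ are evaluated on the front.

If $\sigma>c_0$, this equals $f(\sigma;V,W)$ by Proposition \ref{prop:trace}. If $\sigma=c_0$, it is at most $f(c_0;V,W)+D(c_0,V)$. For $c_0$ close to $c(V_0)$ and small $t$, the term $D(c_0,V)$ is as small as we like, while $\bar\sigma-c_0$ stays bounded below.

The left state $\bar V$ of the reference shock satisfies $|V-\bar V|\le C|\ell-\bar\ell|\le CtR$. By Lemma \ref{lemma:shock}, in both cases the contribution is at most $-\frac\kappa2(\sigma-\bar\sigma)^2+Ct^2R^2$. The front $X_+$ is treated in the same way.

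\step{5} \emph{Conclusion.} Summing up and using $\mu\le0$ elsewhere, we obtain
$$
\mc H(t)+\frac\kappa2\sum\int_0^t(\sigma-\bar\sigma)^2\le C\int_0^t\big(s^2R^2+R\sqrt{\mc H}\big)\dif s+o(1)\,\mc H^*(t).
$$
By \eqref{eq:hardy} and Young's inequality, for small $t$ we get $\mc H=0$ and $\sigma=\bar\sigma$. So $\ell=\bar\ell$, and $U$ is the same function of $(t,M)$ as $\bar U$ is of its own mass potential. The two mass potentials agree near $x=-r$ and solve the same equation $M_x=1/\bar v(t,M)$. Hence they coincide, and $U=\bar U$ near the origin.
\end{proof}

\section{The inviscid limit}\label{sec:NS}
We use the following results of \cite[Theorem 2.1 and Section 3]{CP10}. Let $U^*$ be a smooth state function away from vacuum, equal to $U_0$ for large $|x|$. Under \eqref{eq:data}, for every compact interval $I$ and uniformly in $\varepsilon$,
\begin{equation}\label{eq:CP}
\sup_{t\le T}\int\eta(U^\varepsilon|U^*)\dif x+\varepsilon\int_0^T\!\!\int_\R\big(|u_x^\varepsilon|^2+|h^\varepsilon_x|^2\big)+\int_0^T\!\!\int_I\big((\rho^\varepsilon)^{\gamma+1}+\mc C(U^\varepsilon)\big)\le C .
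\end{equation}
Moreover, every sequence $\varepsilon\to0$ has a subsequence along which $(\rho^\varepsilon,\rho^\varepsilon u^\varepsilon)$ converges a.e.\ and in $\mathbf L^1_\loc$. The limit $U$ is a weak solution with datum $U_0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:uniq}, it suffices to check that $U$ satisfies Definition \ref{def:fes}.

\step{1} The bounds in (i) follow from \eqref{eq:CP} and Fatou's lemma. Since $U^*_x$ has compact support, the energy identity for \eqref{eq:NS} and \eqref{eq:CP} give
$$\int\eta(U^\varepsilon(t)|U^*)\le\int\eta(U_0^\varepsilon|U^*)+Ct .$$
In the limit, $\int\eta(U(t)|U^*)\le\int\eta(U_0|U^*)+Ct$. The difference $\eta(U|U_0)-\eta(U|U^*)$ is affine in $(\rho,\rho u)$, with bounded coefficients of compact support. Weak continuity in time then gives $\int\eta(U(t)|U_0)\to0$.

\step{2} Let $\pi=c_\lambda(1-s^2)_+^\lambda\dif s$, so that $\eta_g=\rho\int g(u+sh)\dif\pi$. For $g\in C_c^2$, smooth solutions of \eqref{eq:NS} satisfy
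$$
\partial_t\eta_g+\partial_xq_g=\varepsilon\,\partial_x\Big(u_x\int g'(u+sh)\dif\pi\Big)-\varepsilon\int g''(u+sh)\,(u_x^2+s\,h_xu_x)\dif\pi .
$$
The first term on the right tends to zero in distributions. The second has the form $\int_\xi g''\dif m^\varepsilon$, and by \eqref{eq:CP} the measures $m^\varepsilon$ have bounded total variation. A vague limit $m$ satisfies (ii).

\step{3} Let $\zeta_N(\xi)=N^{-1}\sum_{j=1}^N\zeta(2^{-j}\xi)$, which tends to $1$ pointwise. We claim that
$$
\Big|\int s\,\zeta_N(u+sh)\dif\pi\Big|\le \frac CN\qquad\text{for all }u,h .
$$
The terms with $2^j\ge|u|+h$ vanish, because $\pi$ is even. If $2^j\le(|u|+h)/8$, the term vanishes unless $h\ge\frac38(|u|+h)$, and then it is at most $C2^j/h$. At most three terms remain, and the claim follows.

For a test function $\phi(t,x)\ge0$, the part of $\int\phi\,\zeta_N\dif m^\varepsilon$ that contains $u_x^2$ is nonpositive. By the claim and \eqref{eq:CP}, the rest is at most $C\|\phi\|_\infty/N$. Letting $\varepsilon\to0$ and then $N\to\infty$ gives (iii).
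\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:large}]
The function $U(t/\varepsilon,x/\varepsilon)$ solves \eqref{eq:NS} with viscosity $\varepsilon$. With respect to the Riemann datum, both integrals in \eqref{eq:data} are $O(\varepsilon)$. So Theorem \ref{thm:main} applies for every $T$.
\end{proof}

\end{document}
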